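\documentclass[10pt]{amsart}
\usepackage{amssymb,a4wide}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Gromov--Hausdorff robustness of topological entropy]{Gromov--Hausdorff robustness of topological entropy\\ for geodesic flows on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that finitely many distances bound the topological entropy of a geodesic flow on a closed surface from below, with arbitrarily small loss. Given a Riemannian or reversible Finsler metric, every Riemannian metric that contains an almost isometric copy of a suitable finite subset has almost as much entropy. No non-degeneracy is assumed, and there is no bound on curvature, area or diameter.

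Hence topological entropy is lower semi-continuous under Gromov--Hausdorff convergence and under pointwise convergence of distance functions. The special case of $C^0$ convergence settles a conjecture and a question of Alves, Dahinden, Meiwes and Merlin. The main tool is a growth rate attached to a closed curve, which is monotone along the curve shortening flow and recovers the entropy on closed geodesics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}

Let $Q$ be a closed connected surface. We ask how well one has to know a metric on $Q$ in order to be sure that its geodesic flow is chaotic.

\emph{The $C^0$ problem.} The geodesic equation involves derivatives of the metric, and a $C^0$-small perturbation can raise the topological entropy $\htop$ as much as one likes \cite{ADMM}. Alves, Dahinden, Meiwes and Merlin found many situations in which such a perturbation cannot destroy it. They conjectured that on surfaces positive entropy is always $C^0$-robust, and asked whether $\htop$ is even lower semi-continuous \cite[Conjecture 2, Question 3]{ADMM}. Alves, Dahinden, Meiwes and Pirnapasov \cite{ADMP} proved lower semi-continuity at non-degenerate metrics on orientable surfaces, and conjectured it at all metrics. Their proof uses holomorphic curves in the thin symplectic cobordism between two nearby unit cotangent bundles.

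\emph{Distances instead of tensors.} The model for these questions is the volume entropy, which depends only on the distance function. This suggests a stronger question: is $\htop$ robust when the surface is perturbed merely as a metric space? Such perturbations are far from $C^0$-small. One may, for instance, keep a fine network of fast roads and make the rest of the surface very slow. The area can then tend to infinity, the limit can be a non-Riemannian Finsler metric, and there is no thin cobordism.

\subsection{Results, strategy and layout of the paper}

Throughout, a \emph{metric} is a smooth, fibrewise strongly convex, reversible Finsler metric. The letter $g$ is reserved for Riemannian ones. We write $d_F$ and $\ell_F$ for distance and length.

\begin{theorem}\label{thm:main}
Let $F$ be a metric on $Q$ and let $\eta>0$. There are a finite set $Y\subset Q$ and $\delta>0$ with the following property. If $g$ is any Riemannian metric on $Q$, and some map $f:Y\to Q$ satisfies
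\begin{equation}\label{eq:copy}
|d_g(f(y),f(y'))-d_F(y,y')|<\delta\qquad\text{for all }y,y'\in Y,
\end{equation}
then $\htop(g)>\htop(F)-\eta$.
\end{theorem}

The set $f(Y)$ is not required to be nearly dense in $(Q,g)$.

\begin{corollary}\label{cor:GH}
Suppose that $(Q,g_n)\to(Q,F)$ in the Gromov--Hausdorff sense, or that $d_{g_n}\to d_F$ pointwise on $D\times D$ for a dense set $D\subset Q$. Then
\[\liminf_{n\to\infty}\htop(g_n)\ge\htop(F).\]
In particular, on every closed surface $\htop$ is $C^0$ lower semi-continuous at every Riemannian metric, and it is robust wherever it is positive.
\end{corollary}

Thus homogenization cannot create entropy, and a smooth Gromov--Hausdorff limit of Riemannian metrics of zero entropy on $Q$ has zero entropy. It also follows that taking the lower limit over Riemannian approximations extends $\htop$ to singular length metrics without changing its value at any smooth Riemannian metric. This is the consistency that Alves and Meiwes \cite{AMe2} expect for their entropy of continuous metrics.

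\begin{corollary}\label{cor:balls}
For every $g_0$ and $\eta>0$ there is $\rho>0$ with the following property. If $g=g_0$ outside finitely many disjoint closed $g_0$-balls whose radii sum to less than $\rho$, then $\htop(g)>\htop(g_0)-\eta$.
\end{corollary}

As in \cite{ADMM}, we first find a configuration that forces entropy and then show that it persists. Our configuration is a single closed curve $K$ without self-tangencies. We filter the free loop space by the number of crossings with $K$, and define a growth rate $\Gamma(g,K)$ of the resulting homology (Definition \ref{def:Gamma}).

\begin{theorem}\label{thm:Gamma}
The number $\Gamma(g,K)$ does not decrease when $K$ moves by the curve shortening flow, as long as no self-tangency occurs. Moreover,
\[\htop(g)=\sup\{\Gamma(g,K)\mid K\text{ is a prime closed geodesic of }g\}.\]
\end{theorem}

Section \ref{sec:Gamma} proves the monotonicity and the upper bound for $\Gamma$. In Section \ref{sec:horseshoe} we find a closed $F$-geodesic $K$ that detects almost all the entropy of $F$. In Section \ref{sec:survive} we show that some curve near $K$ flows to a prime closed $g$-geodesic without becoming self-tangent. Both steps need upper bounds for the $g$-length of only a compact family of arcs. Section \ref{sec:distances} obtains these bounds from \eqref{eq:copy}, away from a bounded number of points, and completes the proof.

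\subsection{Related developments}

Forcing of entropy by links of periodic orbits is due to Alves and Pirnapasov \cite{AP}, and Meiwes \cite{Me} showed that links recover the entropy. The plan of following such a link and excluding its collapse comes from \cite{AMe1,ADMP}. Our $\Gamma$ is a Morse-theoretic counterpart of the growth rates in \cite{AP}, and a relative of the barcode entropy of \cite{GGM}. It builds on Angenent's flat knots \cite{An2} and on the discretized braids of \cite{GVV}. What is new is that $\Gamma$ is defined for curves that are not geodesics, and that it is monotone.

Proposition \ref{prop:survive} adapts the idea of the $C^0$ stability theorem for flat links of Alves and Mazzucchelli \cite{AMa}. Lemma \ref{lem:pants} uses Fried's pair of pants \cite{Fr}, which also appears in \cite{Me}. The treatment of bad faces in Section \ref{sec:distances} follows \cite{DM} and the retractable necks of \cite{ADMM}. For Hamiltonian surface diffeomorphisms, Alves, Meiwes and Sohn \cite{AMS} recently proved robustness under deformations supported in discs of small area. Corollary \ref{cor:balls} is a Riemannian result in the same spirit.

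\subsection{Setup and definitions}

The surface need not be orientable. Homology of loop spaces has coefficients in $\Z/2$. A \emph{chord} is a short minimizing geodesic segment, and a \emph{polygon} is a chain of chords. A \emph{flat link} is a finite union of smooth immersed closed curves without tangencies or self-tangencies. A \emph{flat knot} has one component. Triple points are allowed, and crossings are counted as pairs of parameters. Local branches are called \emph{sheets}.

\begin{definition}
Extend a flat knot $K$ to an immersion of a thin annulus or M\"obius strip, its \emph{band}, with a transverse coordinate $u$ (defined up to sign) that vanishes on the core. For a path or loop $c$, consider all maximal lifts of parts of $c$ to the band. The \emph{crossing number} $i(c,K)$ is the total number of sign changes of $u$ along these lifts. Zeros are ignored and closed lifts are read cyclically. \hfill$\triangle$
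\end{definition}

This number does not depend on the band, is lower semi-continuous in $(c,K)$, and is the usual one when $c$ is transverse to $K$. If $K$ is a geodesic, a chord meets a sheet at most once or lies in it. So replacing a short arc by a chord does not increase $i$, and for a polygon $i$ can be read from the signs of $u$ at the vertices. Let $i^+$ be the largest count obtainable by giving signs to the zeros among these values. Both counts depend only on the vertices, and $i^+$ is upper semi-continuous when the vertices and $K$ move.

\subsubsection*{Curve shortening} We use the following facts about the curve shortening flow of a Riemannian metric.
\begin{enumerate}
\item[(C1)] The number of crossings of a link does not increase, and it drops when a tangency occurs \cite{An1,An2}.
\item[(C2)] Call a simple subloop a \emph{$\rho$-loop} if it bounds a disc of area at most $\rho$ with a convex corner. If a curve becomes singular while its length stays bounded below, then for each $\rho>0$ it has a $\rho$-loop shortly before. For small $\rho$, a $\rho$-loop persists as long as the flow exists and has no self-tangency. See \cite[Lemmas 5.3, 5.4]{An2} and \cite[\S2.1]{AMa}.
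\item[(C3)] If a solution exists for all time and its length stays bounded below, its curvature tends to zero with all derivatives. It then subconverges smoothly to a possibly iterated closed geodesic \cite{Gr,An2}.
\item[(C4)] The smooth convex boundary of a disc is a geodesic, or becomes strictly convex and moves inwards. It shrinks to a point or subconverges to a simple closed geodesic \cite{Gr}.
\end{enumerate}

\subsection*{A preliminary monotonicity lemma}
A closed polygon \emph{runs along} $K$ if it has a closed lift to the band on which $u\equiv0$.

\begin{lemma}\label{lem:sturm}
Let $K$ be a prime closed geodesic. Let a closed polygon, or a polygon with fixed endpoints off $K$, move by
\begin{equation}\label{eq:flow}
\dot x_j=a_j\exp_{x_j}^{-1}x_{j-1}+b_j\exp_{x_j}^{-1}x_{j+1},\qquad a_j,b_j>0 .
\end{equation}
Then $i$ does not increase. Unless the polygon runs along $K$, we have $i^+(x(t))\le i(x(0))$ for all $t>0$. This holds for each lift to the band separately.
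\end{lemma}

\begin{proof}
The $C^1$ function $du_x(\exp_x^{-1}x')$ vanishes when $u(x)=u(x')=0$, because $K$ is a geodesic. So it equals $\alpha u(x')+\beta u(x)$ with continuous coefficients, and $\alpha>0$ for $x'$ near $x$. The values $u(x_j)$ along a lift therefore solve a linear tridiagonal system with positive off-diagonal coefficients. Locally in time the vertices at the ends of a non-closed lift keep their signs. The claim is now the discrete Sturm theorem \cite{Sm}; see also \cite{GVV}.
\end{proof}

\section{A lower bound for entropy that grows under curve shortening}\label{sec:Gamma}

For an $H^1$ loop $c:\R/\Z\to Q$ put $\|c\|=(\int F(\dot c)^2)^{1/2}$. This is the length if $c$ has constant speed. Fix $B=400$.

\begin{definition}\label{def:Gamma}
For a metric $F$ and a flat knot $K$, consider the pairs of loop spaces
\[P(m,T)=\big(\{\|c\|<T,\ i(c,K)\le m\},\ \{\|c\|<T,\ i(c,K)<m-B\}\big).\]
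Put
\[r(T)=\sup_{m\in\Z}\ \inf_{T'\ge T}\ \rank\big(H_*P(m,T)\to H_*P(m+B,T')\big)\]
and $\Gamma(F,K)=\limsup_{T\to\infty}T^{-1}\log^+r(T)$. \hfill$\triangle$
\end{definition}

If $F'\le\lambda F$ then $\Gamma(F',K)\ge\Gamma(F,K)/\lambda$.

Suppose that $K$ is a geodesic. The usual retraction of $\{\|c\|<T\}$ onto $n$-gons, for large $n$, does not increase $i$. On $n$-gons let $\phi_t$ be the flow \eqref{eq:flow} with $a_j=b_j=1$. It strictly decreases $\|\cdot\|$ away from critical points. Indeed, if $v,w$ are the two vectors in \eqref{eq:flow}, the vertex $x_j$ contributes a negative multiple of $(\mathcal Lv+\mathcal Lw)(v+w)$, and the Legendre transform $\mathcal L$ is odd and strictly monotone. The same applies to paths with fixed ends.

\subsection{Comparison with the entropy}

\begin{proposition}\label{prop:upper}
If $K$ is a prime closed $F$-geodesic without triple points, then $\Gamma(F,K)\le\htop(F)$.
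\end{proposition}

\begin{proof}
Let $n_T(x,y)$ be the number of geodesics from $x$ to $y$ of length less than $T$. The area formula and Yomdin's theorem \cite{Yo} bound the exponential growth rate of $\int n_T(x,y)\,dy$ by $\htop(F)$. By Borel--Cantelli the same bound holds for $n_T(x,y)$ for almost every $y$. Take such a pair, non-conjugate and off $K$, and define $P_{xy}(m,T)$ using paths from $x$ to $y$. Geodesics from $x$ are transverse to $K$, so $i$ is constant near each critical point in the space of polygons. As $\phi_t$ preserves the sublevel sets of $i$, the Morse inequalities give
\[\dim H_*P_{xy}(m,T)\le n_T(x,y).\]

Take a fine smooth triangulation of $Q$ having $K$ as a subcomplex. For $k=0,1,2$, let $U_k$ be the disjoint union of the open stars, in the barycentric subdivision, of the barycentres of $k$-simplices. These sets cover $Q$. Each component $U$ of an intersection of some of them is an open star and meets at most two sheets. It contracts to its centre along straight tracks, each of which lies in one open simplex apart from its end.

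Let $P_U$ be the part of $P$ where $c(0)\in U$, and choose $x,y\in U$ as above. Adding tracks turns such a loop into a path from $x$ to $y$, and adding two more closes it up again. The composition is homotopic to the inclusion. All this uses six tracks, which add at most $100$ crossings. So for some constant $D$ the map
\[H_*P_U(m,T)\to H_*P_U(m+100,T+D)\]
factors through the homology of a pair $P_{xy}$, and has rank at most $n_{T+D}(x,y)$.

If $A_k\to X_k\to C_k$ are exact sequences, natural in $k=0,1,2$, then
\[\rank(X_0\to X_2)\le\rank(C_0\to C_1)+\rank(A_1\to A_2);\]
compare \cite{BP}. Apply this to the Mayer--Vietoris sequence of $U_0$ and $U_1\cup U_2$, and then to those of $U_1\cup U_2$ and $U_0\cap(U_1\cup U_2)$. It follows that the rank of $H_*P(m,T)\to H_*P(m+400,T+4D)$ is bounded by a fixed finite sum of numbers $n_{T+4D}(x,y)$.
\end{proof}

\subsection{The monotonicity formula}

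\begin{proposition}\label{prop:mono}
Let $K_s$, $0\le s\le1$, be a smooth family of flat knots in $(Q,g)$, with geodesic curvature $\kappa$ and normal velocity $V$. Then
\[\Gamma(g,K_1)\ge e^{-A}\,\Gamma(g,K_0),\qquad A=\int_0^1\max_{K_s}(-\kappa V)_+\,ds.\]
For the curve shortening flow $V=\kappa$, so $A=0$.
\end{proposition}

\begin{proof}
\step{Step 1: Making the knots geodesic.} Use Fermi coordinates $(t,u)$ on the band of $K_s$, so that $|\partial_t|=1-\kappa u+O(u^2)$. The tangent lines of $K_s$ form an embedded circle in the projectivized tangent bundle. Let $\chi_s$ be a cutoff supported in a tubular neighbourhood of this circle and equal to $1$ near it. On its support the sheet, and hence $(t,u)$, is well defined. Let $w$ be an odd function supported in $[-\rho,\rho]$ with $w'(0)=1$ and $-\rho\le w'\le1$. Put
\begin{equation}\label{eq:G}
G_s(v)=\exp\big(\chi_s(v)\,\kappa(t)\,w(u)\big)\,|v|_g .
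\end{equation}
For small $\rho$ this is a metric. By the first variation formula, $K_s$ is a $G_s$-geodesic. At a fixed point of $Q$ we have $\partial_su=-V+O(u)$, and so
\[\partial_s\log G_s=-\chi_s\,\kappa V\,w'(u)+O(\rho)\le\max_{K_s}(-\kappa V)_++O(\rho).\]
Also $G_s\to|\cdot|_g$ uniformly as $\rho\to0$. Given $\eps>0$, fix $\rho$ so that the error term is below $\eps$. It suffices to show $\Gamma(G_1,K_1)\ge e^{-A-2\eps}\Gamma(G_0,K_0)$.

\step{Step 2: Polygons that run along the knot.} Fix an arbitrarily large bound for $\|\cdot\|$ and work with $n$-gons below it. Let $\phi^s_t$ be the flow of $G_s$. Choose $e_0>0$ such that no $G_s$ has a closed geodesic of length at most $3e_0$. Call $x$ \emph{short} if $\|x\|\le e_0$, and redefine $i$ to be $0$ on short polygons. This does not change the homotopy types of our pairs. A homotopy inverse is given by flowing for a time that is infinite on $\{\|x\|\le2e_0\}$, where polygons converge uniformly to constant loops, and zero on $\{\|x\|\ge3e_0\}$.

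On polygons that run along $K_s$, the flow is the discrete heat equation in the arclength parameter. They converge uniformly to constant loops or to the set $E_s$ of equally spaced polygons on iterates of $K_s$. Let $j_{s,s'}$ be the flow of an $s$-dependent vector field that is supported near $E_s$ and, in a smaller neighbourhood $N_s$, keeps the $u$-coordinates of all vertices fixed. Polygons in $N_s$ are transverse to the remaining sheets, so $j_{s,s'}$ preserves their crossing number when $s'$ is near $s$. Since $E_s$ consists of critical points, a small support ensures that this vector field changes $\log\|\cdot\|$ at a rate less than $\eps$.

Fix $t>0$ so large that every polygon running along $K_s$ lies, from time $t$ on, in the interior of $N_s$ or of the set of short polygons.

\step{Step 3: Transport.} Put $\Phi_{s,s'}=j_{s,s'}\phi^s_t$. We claim that, if $|s-s'|$ is small enough, then
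\[i(\Phi_{s,s'}x,K_{s'})\le i(x,K_s)\quad\text{and}\quad i(j_{s',s}\phi^{s'}_\tau\Phi_{s,s'}x,K_s)\le i(x,K_s)\quad(0\le\tau\le t)\]
for all $x$. Short polygons have short images, so they cause no problem. Suppose there are other counterexamples $x_k\to x$ with $s_k,s_k'\to s$ and $\tau_k\to\tau$; take $\tau=0$ for the first inequality. If $x$ does not run along $K_s$, then for large $k$ the left side is at most
\[i^+(\phi^s_{t+\tau}x,K_s)\le i(x,K_s)\le i(x_k,K_{s_k}),\]
by semi-continuity and Lemma \ref{lem:sturm}, applied to the original counts. If $x$ runs along $K_s$, then either the images are short, or every map $j$ is applied in a region where it preserves $i$. Both cases are contradictory, and the claim follows.

Letting $\tau$ decrease from $t$ to $0$ deforms $\Phi_{s',s}\Phi_{s,s'}$ to $\phi^s_t$, which we then deform to the identity. Throughout, $i$ is not increased. Now compose these maps along a fine partition of $[0,1]$. We get maps $\Phi$ from $s=0$ to $s=1$ and $\Psi$ back that do not increase $i$, with $\Psi\Phi$ homotopic to the identity through such maps. The map $\Phi$ multiplies $\|\cdot\|$ by at most $e^{A+2\eps}$. The map $\Psi$ and the homotopy multiply it by at most a constant $M$ that depends only on the family $G_s$ and on $\eps$.

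Hence for $T'\ge e^{A+2\eps}T$ the inclusion $P(m,T)\to P(m+B,MT')$ at $s=0$ factors in homology through the inclusion $P(m,e^{A+2\eps}T)\to P(m+B,T')$ at $s=1$. This proves the proposition.
\end{proof}

\begin{corollary}\label{cor:forcing}
Suppose that the curve shortening flow of $K_0$ exists for all time, consists of flat knots, and subconverges smoothly to a prime closed geodesic $K$. Then $\Gamma(g,K_0)\le\htop(g)$.
\end{corollary}

\begin{proof}
Follow the flow for longer and longer times and then perturb slightly. This gives flat knots $K^n\to K$ without triple points, with $\liminf\Gamma(g,K^n)\ge\Gamma(g,K_0)$ by Proposition \ref{prop:mono}. Their curvature tends to zero in $C^\infty$. So \eqref{eq:G}, with fixed cutoffs, makes $K^n$ a geodesic of a metric $G^n$ that converges smoothly to $g$. Apply Proposition \ref{prop:upper} to $(G^n,K^n)$, and use the upper semi-continuity of $\htop$ in the $C^\infty$ topology \cite{Yo,Ne}.
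\end{proof}

\section{A horseshoe seen from one closed geodesic}\label{sec:horseshoe}

Fix a metric $F$, a number $0<h<\htop(F)$ and a finite set $X\subset Q$.

\subsection{Choice of the horseshoe}
By Katok's theorem for flows, in the form of \cite[Theorem 4]{Me} (see also \cite{Ka,LS}), the geodesic flow has a horseshoe of entropy greater than $h$. This is a hyperbolic embedded suspension of a full shift, given by a Smale horseshoe in a transverse rectangle $\Sigma$. By a \emph{basic set} we mean the suspension of a transitive subshift of finite type in it.

A point of a basic set $\Lambda$ is \emph{two-sided} if $\Lambda$ accumulates on it from both sides, in its stable and in its unstable manifold. The other points lie on the stable or unstable manifolds of finitely many periodic orbits, the \emph{boundary orbits} \cite{NP}.

Along an orbit of the horseshoe let $J^s,J^u$ be the stable and unstable normal Jacobi fields, normalized by $J^s\dot J^u-J^u\dot J^s=1$. The product $\omega=J^sJ^u$ is a continuous function on the horseshoe. It changes sign at each of its zeros along an orbit.

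\begin{lemma}\label{lem:basic}
There are basic sets $\Lambda_0\subsetneq\Lambda$ of entropy greater than $h$ such that no geodesic of $\Lambda$ meets $X$, all points of $\Lambda_0$ are two-sided in $\Lambda$, and either $\omega>0$ on $\Lambda_0$ or every orbit of $\Lambda_0$ meets $\{\omega<0\}$.
\end{lemma}

\begin{proof}
Pass to a power of the return map and discard some symbols. We may then assume that there are $N$ symbols, with return times at most $\tau$ and $\log N>h\tau$. The points of $\Sigma$ whose orbit passes over $X$ within time $\tau$ lie on finitely many $C^1$ arcs. Subdivide them so that each is uniformly transverse to the unstable direction or to the stable one.

On an arc of the first kind, two points of the horseshoe with the same $n$ past symbols are exponentially close. So they share $\lfloor cn\rfloor$ future symbols, for a constant $c>0$. The second kind is symmetric. Thus we avoid $X$ by forbidding at most $CN^n$ words of length $k_n=n+\lfloor cn\rfloor$. The numbers $a_k$ of allowed words satisfy
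\[a_{k+1}\ge Na_k-CN^na_{k+1-k_n}.\]
Choose $N'<N$ with $(N')^{1+c}>N$ and $\log N'>h\tau$. For large $n$, induction gives $a_{k+1}\ge N'a_k$. So a compact invariant set of entropy greater than $h$ avoids $X$, and a small neighbourhood of it contains a suitable $\Lambda$.

To get $\Lambda_0$, forbid long segments of the boundary orbits of $\Lambda$. If $\omega$ is negative somewhere on the result, require in addition that a word forcing $\omega<0$ occurs in every sufficiently long word. Both restrictions cost arbitrarily little entropy.
\end{proof}

\subsection{Cycles and cocycles}
Call a short arc \emph{taut} for a flat knot if, for each sheet, it stays in every closed side that contains both its ends, and it changes side at most once.

\begin{proposition}\label{prop:detect}
There are a two-sided prime closed geodesic $K$ in $\Lambda$, a number $l>0$, and a compact set $\Omega\subset Q$ at distance more than $4l$ from $X$, with the following property. Let $K'$ be a flat knot sufficiently $C^1$-close to $K$. For $p,q\in\Omega$ with $l/2\le d_F(p,q)\le3l$, let $\sigma(p,q)$ be an arc from $p$ to $q$ that depends smoothly on $(p,q)$, is taut for $K'$, and is sufficiently $C^1$-close to the chord. If $\ell_g(\sigma(p,q))\le\lambda\,d_F(p,q)$ for all these pairs, then
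\[\Gamma(g,K')\ge h/\lambda .\]
The required closeness does not depend on $g$.
\end{proposition}

\begin{proof}
For every long prime closed geodesic $\gamma$ in $\Lambda_0$, with $m=i(\gamma,K)$, we construct a class in $H_*P(m,\lambda\ell_F(\gamma)+1)$ for $(g,K')$. The classes with the same $m$ will be linearly independent in every $H_*P(m+B,T')$. For large $T$ there are at least $e^{hT}$ such $\gamma$ of length at most $T$, and they have $m=O(T)$. So this proves the proposition.

\step{Step 1: Strips and strands.} Give each geodesic $\gamma$ of $\Lambda_0$ an immersed normal strip $\R\times(-w,w)$, with coordinates $(t,y)$. The components of the preimage of a curve in the strip are its \emph{strands}. For small $w$, the strands of a geodesic are graphs over the axis or short transverse arcs. They are properly embedded lines, so each separates the strip. The same holds for curves $C^1$-close to a geodesic.

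For prime closed $\gamma$, let $\mathcal U_\gamma$ be the open set of loops that lift to the strip and advance by one period. By expansiveness we can choose $w$ so that a loop close to a prime closed geodesic $\gamma'$ of $\Lambda_0$ lies in $\mathcal U_\gamma$ only if $\gamma'=\gamma$, and then only through the obvious lift. Take $l$ small and let $\Omega$ be a small neighbourhood of the projection of $\Lambda_0$. We need a supply of strands.

\smallskip
$(*)$ \emph{If $t'-t$ exceeds a large constant $R_0$, then for any prescribed signs of $a,b$ there is a Jacobi field $aJ^s+bJ^u$ whose stable part dominates at $t$, whose unstable part dominates at $t'$, and which is a limit of rescaled strands of orbits in $\Lambda$.}
\smallskip

Indeed, by compactness each point of $\Lambda_0$ has neighbours in $\Lambda$ at a definite distance on both sides of its unstable manifold. Pulling these back by the flow and using bounded distortion, we get neighbours at a distance comparable to any small $d$. The same holds for stable manifolds. Combine a stable neighbour at time $t$ and an unstable one at time $t'$ by the local product structure, and let $d\to0$. This gives $(*)$.

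Below we ask $K$ to have, near each point of $\Lambda_0$, finitely many strands with certain open properties. By compactness it is enough that $K$ visits finitely many open subsets of $\Lambda$, and some periodic orbit does so. The union of $\Lambda_0$, its time reversal and the boundary orbits has smaller entropy than $\Lambda$, so we can let $K$ visit its complement as well. Then $K$ is two-sided and uniformly transverse to all geodesics of $\Lambda_0$.

\step{Step 2: The case $\omega>0$.} Here $J^s$ and $J^u$ have no zeros, and we take both positive. Up to an error $O(w)$, the logarithmic derivative of a graphical strand solves the Riccati equation of $\gamma$. For that equation $J^u$ is uniformly attracting and $J^s$ is uniformly repelling. So if $w$ is small, a strand that crosses $\gamma$ does so once and leaves the strip in both directions. A strand as in $(*)$ with $ab>0$ leaves in both directions without crossing $\gamma$. We arrange that these statements hold in the strip of twice the width, so that they pass from $K$ to $K'$. We require $K$ to have $B+1$ strands of the second kind close to each point of $\gamma$, on each side.

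A loop in $\mathcal U_\gamma$ must cross the $m$ strands per period that cross $\gamma$. If it has at most $m+B$ crossings, it stays in $|y|\le w/2$. Thus $\mathcal U_\gamma$ is open and closed in $\{i\le m+B\}$ and misses $\{i<m\}$. A loop made of arcs $\sigma$ with vertices on $\gamma$ has exactly $m$ crossings with $K'$, and it lies in no other $\mathcal U_{\gamma'}$. These loops give the required classes, in degree zero.

\step{Step 3: Blocks.} From now on every orbit of $\Lambda_0$ meets $\{\omega<0\}$. The ratio $q=J^s/J^u$ has the sign of $\omega$, and it decreases from $+\infty$ to $-\infty$ between zeros of $J^u$. The times conjugate to $t$ are those at which $q=q(t)$. If $|\omega|$ is bounded below at $t$ and $t'$, and $t'-t\ge R_0$ with $R_0$ large, then $|q(t')|<|q(t)|$. So the segment $\gamma|_{[t,t']}$ is non-degenerate. If it contains $k$ zeros of $J^u$, its Morse index is
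\begin{equation}\label{eq:index}
k\quad\text{if }\omega(t),\omega(t')>0,\qquad\qquad k-1\quad\text{if }\omega(t),\omega(t')<0 .
\end{equation}
In the second case $k\ge1$, so every orbit also meets $\{\omega>0\}$. By compactness there is $c>0$ such that every orbit enters both sets $\{\pm\omega>2c\}$ with bounded gaps.

On a long closed $\gamma$ choose alternately \emph{positive pins}, where $\omega\ge c$, and \emph{negative pins}, where $\omega\le-c$. The gaps should be at least $R_0$ and uniformly bounded. Each pin can be chosen freely in an interval of definite length. Add further points to get $N$ vertices with gaps in $[l,2l]$. A \emph{positive block} joins consecutive positive pins, and a \emph{negative block} joins consecutive negative pins. All possible subdivided blocks form a compact family.

Describe polygons near a block by the $y$-coordinates of their inner vertices. Let $\dot y_j$ be the outgoing slope minus the incoming slope. This flow has the form \eqref{eq:flow} and decreases length. Its linearization at $0$ is minus the Hessian of length, multiplied by a positive diagonal matrix. So $0$ is a hyperbolic rest point, and its unstable dimension is the index $n$ of the block. Let $D^-$ and $D^+$ be small unstable and stable discs.

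The linearization is tridiagonal with positive off-diagonal entries. By the oscillation theorem for such matrices \cite{GK}, a nonzero $y\in D^-$ has at most $n-1$ sign changes, however its zeros are signed. A nonzero $y\in D^+$ has at least $n$ sign changes, with zeros ignored. These are open cone conditions, so they pass from the eigenspaces to the discs.

\step{Step 4: Choice of $K$.} First we make the strands enclose $\gamma$. At any time $t$, one of $J^s,J^u$ has no zero in $[t-3l,t+3l]$, and both have zeros a bounded time before and after. Two strands close to small multiples of this field, of opposite signs, cross each other near those zeros. They enclose $\gamma|_{[t-3l,t+3l]}$ in a \emph{lens}. We require $B+1$ lenses in $|y|<w/2$ at every $t$, formed by distinct strands. Then we fix the discs $D^\pm$ so small that each edge of their polygons lies well inside $B+1$ such lenses.

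Next, for each block and each of the four choices of signs at its ends, we require $B+1$ strands $z$ with these signs that are very small compared with the discs. They exist by $(*)$. By Sturm separation each of them has $n$ or $n+1$ sign changes on the block, and the end signs determine which. This fixes $K$. We now place all pins at a definite distance from $K$.

Let $m_0$ be the number of crossings of a block with $K$. We claim that
\begin{equation}\label{eq:blocks}
\begin{aligned}
i^+&\le m_0\ \text{ on }D^-,&\qquad i^+&<m_0-B\ \text{ on }\partial D^-,\\
i&\ge m_0\ \text{ on }D^+,& i&>m_0+B\ \text{ on }\partial D^+ .
\end{aligned}
\end{equation}
The inequalities on the left hold strand by strand, by Lemma \ref{lem:sturm}, since the orbits in $D^\pm$ are asymptotic to $0$. The crossings of $y$ with a small strand $z$ are the sign changes of
\[(-z_{\rm start},\ y_1-z_1,\ y_2-z_2,\ \dots,\ -z_{\rm end}).\]

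Let $y\in\partial D^-$. All signings of its zeros that give exactly $n-1$ sign changes begin with the same sign, since leading zeros must alternate. Give $-z_{\rm start}$ this sign, or any sign if there is no such signing. The sequence then has at most $n$ sign changes. Choose the sign of $z_{\rm end}$ so that $z$ itself has $n+1$.

Let $y\in\partial D^+$. Give $-z_{\rm start}$ the sign opposite to the first nonzero entry of $y$. The sequence has at least $n+1$ sign changes. Choose the sign of $z_{\rm end}$ so that $z$ has $n$.

In both cases the inequality is strict for $B+1$ strands, which proves \eqref{eq:blocks}. By semi-continuity and compactness, \eqref{eq:blocks} remains true for the vertex counts with respect to every $K'$ close to $K$.

\step{Step 5: The classes.} Let $W^-$ be the product of the discs $D^-$ over the positive blocks of $\gamma$, and let $W^+$ be the product of the discs $D^+$ over the negative blocks. Both lie in the space $\R^N$ of closed polygons near $\gamma$. If $J^u$ has $k$ zeros per period, then \eqref{eq:index} gives $\dim W^-=k$ and $\dim W^+=N-k$. Length has a strict non-degenerate maximum at $0$ on $W^-$, and a strict non-degenerate minimum at $0$ on $W^+$. So $W^-$ and $W^+$ meet only at $0$, and transversally.

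For $y\in W^-$, join consecutive vertices by the arcs $\sigma$ and use constant $g$-speed. These loops have $g$-length at most $\lambda\ell_F(\gamma)$. By tautness and \eqref{eq:blocks} they have $i\le m$, and $i<m-B$ on $\partial W^-$. So they define a class $z_\gamma\in H_kP(m,\lambda\ell_F(\gamma)+1)$.

Now suppose that the lift of a loop $c\in\mathcal U_\gamma$ passes, at cyclically ordered times $t_1,\dots,t_N$, through the vertices of some $y\in W^+$. Strands separate the strip, so $c$ crosses each strand of $K'$ at least as often as the sequence of vertices changes side. If the piece of $c$ between two consecutive vertices leaves a lens around that edge, it makes two additional crossings. Hence $i(c,K')\ge m$. If moreover $i(c,K')\le m+B$, then $y\notin\partial W^+$ and $c$ stays in $|y|\le w/2$.

Consequently, for a compact family of loops in $\{i\le m+B\}$, the data $(c,t_1,\dots,t_N)$ as above form a compact set that avoids both $\partial W^+$ and $\{i<m\}$. The codimension of $W^+$ in $Q^N$ is $N+k$. So the mod $2$ intersection number of the evaluation map $(c,t)\mapsto(c(t_j))_j$ with $W^+$, taken along this compact set, is a linear form on $H_kP(m+B,T')$. It equals $1$ on $z_\gamma$. By Step 1 it vanishes on $z_{\gamma'}$ for $\gamma'\ne\gamma$. The classes are therefore independent.
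\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Gamma}]
The monotonicity is Proposition \ref{prop:mono}. Corollary \ref{cor:forcing} gives $\Gamma(g,K)\le\htop(g)$ for prime closed geodesics. For the reverse inequality apply Proposition \ref{prop:detect} with $F=g$, $K'=K$, $\lambda=1$, and $\sigma$ the chords.
\end{proof}

\section{Robustness of the closed geodesic}\label{sec:survive}

Let $K$ be as in Proposition \ref{prop:detect}. Under the flow of another metric, a curve near $K$ might converge to an iterated geodesic. We add three closed geodesics that rule this out. Let $k_0=2I_K+2$, where $I_K$ is the number of self-crossings of $K$, and put $\mathbb D=(\ell_F(K)/k_0!)\,\Z$.

\begin{lemma}\label{lem:pants}
There are closed geodesics $R_1,R_2,R_3$ in $\Lambda$, with lengths not in $\mathbb D$, such that $R_1+R_2-R_3$ is null-homologous and
\begin{equation}\label{eq:two}
i(R_1,K)+i(R_2,K)-i(R_3,K)=\pm2 .
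\end{equation}
\end{lemma}

\begin{proof}
Let $K^\pm$ be the two oriented lifts of $K$ to the unit tangent bundle. Take $v\in K^+\cap\Sigma$ and a small neighbourhood of $v$ in $\Sigma$ that contains no other point of $K^\pm$. Draw unstable leaves horizontally. As $v$ is two-sided, there are two admissible words $a,b$ that begin and end with long pieces of the itinerary of $v$, with the following property. The vertical strips of $a$ and $b$ pass just to the left and right of $v$, and their horizontal images pass just above and below $v$. The middle parts of $a$ and $b$ can be chosen freely. Let $R_1,R_2,R_3$ be the periodic orbits of $a$, $b$ and $ab$.

In the vertical strip of $a$, join the point of $R_1$ to that of $R_3$ by an unstable segment followed by a stable one. Flow this arc through the word $a$. Do the same with $R_2$ and $b$. The two arcs and their images bound a small rectangle around $v$, with stable and unstable sides. Together with the two flow strips it forms a $2$-chain $\Pi$ with boundary $\pm(R_1+R_2-R_3)$. The strips miss $K^\pm$, so $\Pi\cdot(K^++K^-)=\pm1$.

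The unit vectors based on $K$, cut along $K^\pm$ and co-oriented by the flow, form a $2$-chain with boundary $2(K^++K^-)$. Its intersection number with $R_j$ is $i(R_j,K)$. The symmetry of linking numbers gives \eqref{eq:two}.

By Stokes' theorem, $|\ell_F(R_1)+\ell_F(R_2)-\ell_F(R_3)|$ is the symplectic area of the rectangle. This is nonzero and as small as we like. So some periodic word $o$ of $\Lambda$ has length $\ell_o\notin\frac12\mathbb D$. Insert $o^p$ in the middle of $a$ and $o^q$ in the middle of $b$. As $p,q\to\infty$, the three lengths are
\[c_1+p\ell_o,\qquad c_2+q\ell_o,\qquad c_3+(p+q)\ell_o\]
up to errors that tend to zero. The multiples of $\ell_o$ accumulate on a subgroup of $\R/\mathbb D$ with at least three elements. In it choose $x\ne-c_1$, and then $y\ne-c_2,\,-c_3-x$. Letting $p\ell_o\to x$ and $q\ell_o\to y$ keeps all three lengths out of $\mathbb D$.
\end{proof}

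Let $L$ be the flat link formed by $K$ and the distinct prime geodesics that underlie the $R_j$. The lengths of the latter are not in $\mathbb D$ either. Choose closely spaced, disjoint, tiny transversals to $L$, each meeting $L$ once, and consider polygons with one vertex on each. The components of $L$ are hyperbolic. So there are Morse coordinates $(\xi,\theta)$, chosen separately for each component, in which the length of the polygon is $\ell_F(L)+|\xi|^2-|\theta|^2$.

\begin{proposition}\label{prop:survive}
For every small $a>0$ there is $\eps>0$ with the following property. Let $L_\theta$, $|\theta|\le a$, be a smooth family of flat links, $C^1$-close to $L$, that pass through the vertices of the polygons $(0,\theta)$. Suppose that $d_g\ge d_F-\eps$, and that the $g$-length of each component of $L_\theta$ exceeds the $F$-length of its polygon by at most $\eps$. Then for some $\theta$, the component $K_\theta$ near $K$ satisfies the hypothesis of Corollary \ref{cor:forcing}.
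\end{proposition}

\begin{proof}
Write $L^s_\theta$ for the curve shortening flow of $g$, and $I$ for the number of crossings of $L$. Let $W$ be the disc of polygons $(\xi,0)$ with $|\xi|\le a$. Let $Z$ be the set of triples $(\theta,s,(t_j))$ such that $L_\theta^s$ is defined and passes, at the cyclically ordered parameters $t_j$, through the vertices of a polygon in $W$.

\step{Step 1: Links in $Z$.} Length decreases along the flow, and $d_g\ge d_F-\eps$. So on $Z$ we have
\[\ell_F(L)+|\xi|^2-O(\eps)\le\ell_g(L_\theta^s)\le\ell_F(L)-|\theta|^2+O(\eps).\]
Thus $|\xi|^2+|\theta|^2=O(\eps)$, and $Z$ avoids the boundaries of both discs. The same estimate shows that each component has its original $F$-length up to $O(\eps)$, at all times up to $s$. It also shows that if $z,z'$ lie in this order between consecutive vertices $p,q$, then
\[d_F(p,z)+d_F(z,z')+d_F(z',q)\le d_F(p,q)+O(\eps).\]
So after reparametrization $L^s_\theta$ is uniformly close to $L$, and every crossing of $L$ persists. By (C1), all the links $L_\theta^{s'}$ with $s'\le s$ are flat and have exactly $I$ crossings.

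In particular, each subloop of $L_\theta^s$ is uniformly close to a subloop of $L$. For each subloop of $L$ fix two small balls off $L$, on opposite sides of one of its simple points. A nearby simple loop crosses a short arc between these balls an odd number of times. So any disc that it bounds contains one of them. Hence there is $\rho=\rho(g)>0$ such that no link in $Z$ has a $\rho$-loop.

\step{Step 2: A trajectory that survives.} Take points of $Z$ with $\theta_n\to\theta$ and $s_n\to s\in[0,\infty]$. By (C1) and continuous dependence, the flow of $L_\theta$ has no tangency before time $s$ as long as it exists. Its components have lengths bounded below. If it became singular at a finite time not later than $s$, then by (C2) it would have a $\rho/2$-loop shortly before. For large $n$ the flow of $L_{\theta_n}$ would then have a $\rho$-loop, and would keep it until time $s_n$. This contradicts Step 1.

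It follows that $Z\cap\{s\le S\}$ is compact for every $S$. The mod $2$ intersection number with $W$ of the evaluation map in the variables $(\theta,(t_j))$ is therefore independent of $s$. It equals $1$ at $s=0$. So $Z$ has points with $s_n\to\infty$, and a limit $\theta$ of the $\theta_n$ gives a flow of flat links that exists for all time. By (C3) its components subconverge to closed geodesics, whose lengths are the original ones up to $O(\eps)$.

\step{Step 3: The limit is prime.} Suppose that $K^s_\theta$ subconverges to the $k$-fold iterate of a prime geodesic $c$. A connected curve $C^1$-close to such an iterate has at least $k/2-1$ self-crossings, so $k\le k_0$. If another component converged to an iterate of $c$, its $F$-length would be within $O(\eps)$ of a multiple of $\ell_F(K)/k$, and hence of $\mathbb D$. For small $\eps$ this is excluded.

So the limits $R_j^\infty$ are transverse to $c$, and $i(R_j,K)=k\,i(R_j^\infty,c)$. The number $i(R_1^\infty,c)+i(R_2^\infty,c)-i(R_3^\infty,c)$ is even, because $R_1+R_2-R_3$ is null-homologous. Now \eqref{eq:two} gives $k=1$.
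\end{proof}

\section{From finitely many distances to lengths of curves}\label{sec:distances}

A \emph{road system} is a finite set of $F$-geodesic segments, called roads. In this section the curvature of arcs is measured with a fixed auxiliary Riemannian metric.

\subsection{A normal form under an entropy bound}

\begin{proposition}\label{prop:normal}
For every $F$ and $H>0$ there are constants $C,\nu$ with the following property. Given a road system and numbers $\kappa_0,\eps>0$, there are a finite set $Y$ and $\delta>0$ such that every $g$ with $\htop(g)\le H$ that satisfies \eqref{eq:copy} has, after pull-back by a diffeomorphism, these properties.
\begin{enumerate}
\item $d_g\ge d_F-\eps$ everywhere.
\item There is a set $X$ of at most $\nu$ points such that
\[\ell_g(c)\le C\,\ell_F(c)+\eps\]
for every arc $c$ of $F$-length at most $1$ and curvature at most $\kappa_0$ whose $F$-distance from $X$ is at least $\eps$. If in addition $c$ lies on a road, then $\ell_g(c)\le\ell_F(c)+\eps$.
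\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that the roads are short and pairwise disjoint. To achieve this, delete finitely many gaps of tiny total length, and apply the first estimate in (2), with a smaller $\eps$, to the gaps. We use scales $\delta\ll\eps_1\ll r$, with $r$ small in terms of all the data. The constants $c,C$ below depend only on $F$.

\step{Step 1: Identifying the surfaces.} Take a smooth simplicial triangulation $\mathcal T$ of mesh less than $\eps_1$ in which every cycle of three edges bounds a triangle. Let $Y$ consist of its vertices and of very closely spaced points on its edges. For each edge, join the $f$-images of consecutive points by $g$-minimizers. By \eqref{eq:copy}, the paths that belong to two edges can meet only in tiny initial parts at a common vertex.

So the union of these paths contains disjoint trees, one near the image of each vertex, joined by disjoint arcs, one for each edge. Contracting the trees gives an embedding of the $1$-skeleton of $\mathcal T$ in $Q$. If there are $E$ edges, this embedding has at most $2E/3$ faces, each of Euler characteristic at most $1$. By Euler's formula their Euler characteristics add up to the number of triangles of $\mathcal T$, which is $2E/3$. So all faces are discs with three sides. They correspond to the triangles of $\mathcal T$, and the embedding extends to a homeomorphism.

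After applying a homeomorphism, we thus have a graph in $Q$ whose complementary discs have $F$-diameter $O(\eps_1)$, and on which $|d_g-d_F|=O(\eps_1)$. Looking at the first and last point of a minimizer on this graph gives
\begin{equation}\label{eq:lower}
d_g\ge d_F-O(\eps_1)\quad\text{on }Q\times Q .
\end{equation}
Given a short $F$-geodesic segment, take a $g$-minimizer between points of the graph near its ends. By \eqref{eq:lower}, as in Step 1 of Proposition \ref{prop:survive}, it is uniformly close to the segment, and corresponding subarcs have nearly equal lengths. The errors tend to zero with $\eps_1$.

\step{Step 2: A convex tiling.} Cover $Q$, with bounded overlap, by the interiors of $F$-geodesic triangles of size comparable to $r$. Call their slightly extended sides, and the roads, \emph{cores}. Prolong each core by $Cr$ at both ends. Each side is near a bounded number of other segments. So, moving the sides one at a time by a small multiple of $r$, we can make all crossing angles at least $c$. We can also make the distances between distinct crossings and endpoints, and between disjoint segments, at least $cr$.

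Cut each prolongation back to a point where it crosses a core. The resulting graph $\mathcal G$ contains the roads, and has only crossings and T-junctions as vertices. Its faces are convex polygons, uniformly bi-Lipschitz to discs of radius $r$.

Replace each prolonged segment by a nearby $g$-minimizer as in Step 1. Two of these cross exactly when the segments do, and then only once and transversally. Cutting back in the same way gives a graph $\mathcal G'$ that is the image of $\mathcal G$ under a diffeomorphism. Corresponding faces are $O(r)$-close, and the lengths of corresponding edges have ratio close to $1$. All angles of the faces of $\mathcal G'$ are at most $\pi$, and their perimeters are at most $Cr$.

\step{Step 3: Few faces are bad.} Call a face of $\mathcal G'$ \emph{bad} if its interior contains a simple closed geodesic, or a point whose distance from the boundary exceeds the perimeter. In the first case, its \emph{peg} is the open disc bounded by the geodesic. In the second case, it is that point.

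Suppose that there are six disjoint bad faces $D_1,\dots,D_6$, with $D_1,D_2,D_3$ within $F$-distance $\rho_0\ge r$ of each other. Pick a point in each peg, and join the $j$-th to the $(j+3)$-rd by three disjoint arcs. Recording the crossings with these arcs gives a homomorphism from the fundamental group of the punctured surface to $\Z_2*\Z_2*\Z_2$. Take the associated cover, fill in the point pegs as branch points of order two, and remove the preimages of the disc pegs.

Along $\mathcal G'$ there are three loops at a common point $x$, of length at most $C\rho_0$, that encircle $D_1,D_2,D_3$. Their images are conjugates of the three generators. By Kurosh's theorem they generate a free product of three groups of order two. So at least $2^n$ lifts of $x$ lie within distance $Cn\rho_0$ of a given one. Join them to it by minimizers.

These minimizers do not touch the boundary, which is geodesic. They stay a definite distance from the branch points, since the lifted face around such a point has only twice the original perimeter. Hence they project to $g$-geodesics that keep a fixed distance from the six punctures. Two of them with nearly equal lengths and different lifted endpoints cannot stay uniformly close. As in Manning's argument \cite{Ma}, this gives $\htop(g)\ge\log2/(C\rho_0)$.

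Fix $\rho_0$ so small that this exceeds $H$. By the pigeonhole principle, the number of bad faces is then at most a constant $\nu(F,H)$. Let $X$ consist of one point in each corresponding face of $\mathcal G$.

\step{Step 4: Coordinates in the other faces.} In each face of $\mathcal G'$, round the corners very slightly and run the curve shortening flow for a very short time. This gives a smooth strictly convex disc $D'$. The complement of these discs consists of arbitrarily thin strips along the edges and arbitrarily small pieces at the vertices. In each face of $\mathcal G$ take a central coordinate disc $\Delta$ of radius $cr$. By Step 2, the complement of the discs $\Delta$ can be mapped onto the complement of the discs $D'$ by a diffeomorphism that takes $\mathcal G$ to $\mathcal G'$, has derivative at most $C$, and has constant speed on each $\partial\Delta$. In bad faces extend it arbitrarily.

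In any other face, (C4) shows that the flow foliates $D'$, minus a point, by strictly convex curves of length at most $Cr$. A shortest path from that point to $\partial D'$ has length at most $Cr$; call it the \emph{spoke}. It is transverse to the leaves. Indeed, a tangency is a strict local minimum of the leaf parameter, whereas the spoke starts at the global minimum.

Use polar coordinates $(\rho,\varphi)$ on $\Delta$, with $\rho\le1$, and put $\xi=\varphi-\rho$. Extend our diffeomorphism by a map $\Theta:\Delta\to D'$ that takes circles to leaves at constant speed, and takes the spiral $\xi=0$ to the spoke with speed at most $Cr$. Near the centre use instead a parametrization of a tiny convex disc with small derivative. Let the leaf parameter vary so slowly outside $[\frac13,\frac23]$ that $|d\Theta|\le Cr$ there. In the coordinates $(\rho,\xi)$ we then have, for some $\mu_0>0$,
\[|\partial_\xi\Theta|\le Cr\ \text{ everywhere},\qquad|\partial_\rho\Theta|\le Cr\ \text{ if }\rho\notin[\tfrac13,\tfrac23]\text{ or }|\xi|\le\mu_0 .\]
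Elsewhere $|\partial_\rho\Theta|$ is bounded by a number $M$ over which we have no control.

We hide this region in a thin spiral. Let $\beta$ be a diffeomorphism of the circle that fixes $0$ and $\pi$ and maps the complement of $(\pi-\mu,\pi+\mu)$ into $(-\mu_0,\mu_0)$. Let $b(\rho)$ be a fixed cutoff, supported in $[\frac14,\frac34]$ and equal to $1$ on $[\frac13,\frac23]$. Replace $\Theta$ by
\[(\rho,\xi)\mapsto\Theta\big(\rho,\ (1-b)\xi+b\,\beta(\xi)\big).\]
On the support of $b$, the level curves of $\xi$ have curvature of one sign and of size at least $c/r$, which is much larger than $\kappa_0$. Consider one passage through $\Delta$ of an arc of curvature at most $\kappa_0$. Along it, on the support of $b$, all critical points of $\xi$ are uniformly non-degenerate and of the same type. So the variation of $\beta(\xi)$ is at most $C$, and the length spent in $|\xi-\pi|<\mu$ tends to zero uniformly as $\mu\to0$. If $\mu$ is small in terms of $M$, the image of the passage has $g$-length at most $Cr$.

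An arc $c$ makes at most $C(\ell_F(c)/r+1)$ such passages. This gives the first estimate in (2). The second holds because the roads lie in $\mathcal G$, and (1) follows from \eqref{eq:lower}.
\end{proof}

\subsection{Moving families of arcs onto roads}

\begin{lemma}\label{lem:roads}
Let $c_z:[0,1]\to Q$ be a smooth family of immersed arcs, with $z$ in a compact subset of a finite-dimensional manifold, and let $\eta>0$. There are a road system and a smooth family $\hat c_z$, which is $\eta$-close to $c_z$ in $C^1$ and equal to it near the ends, with the following property. Each $\hat c_z$ splits into a bounded number of subarcs that lie on roads, except for subarcs of total $F$-length at most $\eta$.

If the $c_z$ are taut for a smooth family of flat knots $K_z$, then $\hat c_z$ can be chosen taut as well, provided that we allow subarcs on $K_z$ in addition to those on roads.
\end{lemma}

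\begin{proof}
Embed the parameter space in $\R^d$. Choose constants $1/N\ll\alpha^2$ and $\alpha\ll\eta_1^2$, with $\eta_1\ll\eta$. Divide $[0,1]$ into $N$ equal intervals $I_k$. Take a cubical grid of tiny mesh in $\R^d$, and let the $k$-th grid be its diagonal translate by $k/N$ of the mesh. Every $z$ is very near a wall of at most $d$ of these grids. So there are cutoffs $\lambda_k(z)$, vanishing near the walls of the $k$-th grid, of which all but $d$ equal $1$ at any $z$. Let $b_k$ be a cutoff supported in the interior of $I_k$, equal to $1$ outside a fraction $\eta_1$ of it, with $|b_k'|=O(N/\eta_1)$.

For each cube of the $k$-th grid choose a parameter $z_0$ in it, and declare the chord joining the ends of $c_{z_0}|_{I_k}$ to be a road. For $z$ in the cube, interpolate in a chart from $c_z|_{I_k}$ to this road with weight $\lambda_k(z)b_k$. The change is $O(N^{-2})$ in $C^0$ and $O(1/(\eta_1N))$ in $C^1$. The length left off the roads is $O(\eta_1+d/N)$. This proves the first claim.

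For the second, let $u$ be the band coordinate of a sheet of $K_z$, as a function along $c_z$. If $N|u|+|u'|\le\alpha$ on $I_k$ for some sheet at $z_0$, use that sheet in place of the road, and replace $u$ by $(1-\lambda_kb_k)u$. This preserves tautness for that sheet. The change is $O(\alpha/\eta_1)$ in $C^1$, so it does not affect the other sheets, which are at a definite distance or a definite angle. If there is no such sheet, then for each sheet either $|u'|\ge\alpha/10$ on all of $I_k$, or $N|u|\ge\alpha/10$ on all of $I_k$. The interpolation above then leaves the sequence of signs of $u$ unchanged.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $H=\htop(F)$ is positive, and we need only consider $g$ with $\htop(g)\le H$. Fix $h<H$ and $\lambda>1$ with $h>0$ and $h/\lambda>H-\eta$. Let $C,\nu$ be given by Proposition \ref{prop:normal}.

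\step{Step 1: Families that avoid a given set.} Let $X\subset Q$ have at most $\nu$ points. Take $K,l,\Omega$ from Proposition \ref{prop:detect}, and the link $L$ from Section \ref{sec:survive}. Fix a small $a$, and let $\eps_X$ be given by Proposition \ref{prop:survive}. Smooth the polygons $(0,\theta)$, keeping their vertices and almost keeping their lengths, and apply Lemma \ref{lem:roads} between consecutive vertices. This gives a family $L_\theta$, as $C^1$-close to $L$ as we wish if $a$ is small. Its lengths are arbitrarily close to those of the polygons, and its length off the roads is arbitrarily small.

Next we construct taut arcs for the component $K_\theta$. In the band of $K$ it is a graph $u=\psi_\theta(t)$ with $\psi_\theta$ small in $C^1$. Fix $\alpha_0>0$ much smaller than the $C^1$-separation between the sheets of $K$. If the chord from $p$ to $q$ is $\alpha_0$-close in $C^1$ to a sheet, move $p$ and $q$ by the shear $(t,u)\mapsto(t,u-\psi_\theta(t))$, join their images by a chord, and shear back. The result is taut for that sheet. Cut off the shear as the distance from the sheet grows from $\alpha_0$ to $2\alpha_0$. A chord at $C^1$-distance at least $\alpha_0$ from a sheet is uniformly transverse to it wherever it comes close, so there tautness survives small perturbations.

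We obtain a smooth family of taut arcs, $C^1$-close to the chords. Apply the second part of Lemma \ref{lem:roads} to it, with parameters $(\theta,p,q)$, and call the result $\sigma_\theta(p,q)$. Since $K_\theta$ lies almost entirely on roads, so do these arcs. We make the errors so small that, if length off the roads is multiplied by $C$, then
\begin{itemize}
\item each component of $L_\theta$ is at most $\eps_X/2$ longer than its polygon;
\item each $\sigma_\theta(p,q)$ has length at most $\frac{1+\lambda}2\,d_F(p,q)$.
\end{itemize}
All these curves lie in a compact set that misses $X$.

\step{Step 2: Choice of $Y$ and $\delta$.} The same families avoid every set close to $X$. As $Q^\nu$ is compact, there are finitely many such constructions and a number $\eps_0>0$ such that every set of at most $\nu$ points has distance at least $\eps_0$ from the curves of one of them. Take the union of their road systems, and a bound $\kappa_0$ for the curvature of all their curves. Each curve splits into a bounded number of subarcs on and off the roads. Choose $\eps$ much smaller than $\eps_0$, and so small that its product with this number is much smaller than each $\eps_X$ and each $(\lambda-1)l$. Let $Y$ and $\delta$ be given by Proposition \ref{prop:normal}.

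\step{Step 3: Conclusion.} Let $g$ satisfy \eqref{eq:copy}. Pull it back as in Proposition \ref{prop:normal}, and select a construction that avoids the exceptional set. By the choice of $\eps$, the family $L_\theta$ satisfies the hypotheses of Proposition \ref{prop:survive}, and $\ell_g(\sigma_\theta(p,q))\le\lambda\,d_F(p,q)$ for all $\theta,p,q$. For the parameter $\theta$ given by that proposition, Corollary \ref{cor:forcing} and Proposition \ref{prop:detect} yield
\[\htop(g)\ge\Gamma(g,K_\theta)\ge h/\lambda>\htop(F)-\eta.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:GH} and \ref{cor:balls}]
Gromov--Hausdorff convergence gives \eqref{eq:copy} for large $n$. So does pointwise convergence on $D\times D$, if $f$ moves each point of $Y$ slightly into $D$.

For Corollary \ref{cor:balls}, let $f$ move each point of $Y$ that lies in one of the balls to the boundary of that ball. Given a path between two points of $f(Y)$, we can successively replace its part between the first and last visit to a ball by an arc of the boundary circle. This adds $O(\rho)$ to its length in either metric, and gives a path on which $g=g_0$. So $|d_g-d_{g_0}|=O(\rho)$ on $f(Y)$, and Theorem \ref{thm:main} applies.
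\end{proof}

\end{document}
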